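\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{claimm}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^{\infty}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Connected subsets of $\ell_2$]{Connected subsets of $\ell_2$ are not oscillation stable.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no connected subset of $\ell_2$ with more than one point is oscillation stable. The case of the unit sphere is the distortion theorem of Odell and Schlumprecht, which is therefore a consequence of connectedness and of the Euclidean metric alone. The same conclusion follows for connected separable metric spaces of negative type, and for all non-trivial orbits of unitary representations of connected Polish groups.
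\end{abstract}

\maketitle

\section{Introduction.}

This article identifies a metric reason for the distortion of Hilbert space. Let $X$ be a metric space. A \emph{copy} of $X$ is a subset of $X$ isometric to $X$. The space $X$ is \emph{oscillation stable} when for every bounded uniformly continuous $f:X\longrightarrow\mathbb{R}$ and every $\eps>0$, there is a copy $C$ such that
\[ \sup\{|f(x)-f(y)| : x,y\in C\}<\eps. \]
For $\Gamma\subset X$, write
\[ (\Gamma)_\eps=\{x\in X : \exists y\in\Gamma\ \ d(x,y)\leq\eps\}. \]
Then oscillation stability is equivalent to \emph{approximate indivisibility}: for every $\eps>0$, every finite partition of $X$ has a part $\Gamma$ such that $(\Gamma)_\eps$ includes a copy (see \cite[Theorem 9.1]{Sa2}).

The first space for which this property was studied is the unit sphere $\Sp$ of $\ell_2$. By a theorem of Milman \cite{Mil}, a uniformly continuous function on $\Sp$ is almost constant on spheres of arbitrarily large finite dimension. Nevertheless:

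\begin{thm*}[Odell--Schlumprecht \cite{OS}]
The sphere $\Sp$ is not oscillation stable.
\end{thm*}

Other spheres behave in the opposite way. Gowers \cite{Go} proved that the unit sphere of $c_0$ is oscillation stable. For the Urysohn sphere $\mathbf{S}$, the complete separable ultrahomogeneous space of diameter $1$ that is universal for separable spaces of diameter at most $1$, the answer is also positive:

\begin{thm*}[Nguyen Van Th\'e--Sauer \cite{NS}]
The sphere $\mathbf{S}$ is oscillation stable.
\end{thm*}

The argument of \cite{OS} transports to $\ell_2$ a phenomenon occurring in Banach spaces of Tsirelson type, and it does not single out the metric feature of $\Sp$ that is responsible. Pestov \cite[Question 25]{Pe} asked for a proof resting on the intrinsic geometry of the sphere, and a better understanding of that geometry is a stated motivation of \cite{NS}. Our main result is that connectedness suffices. Following \cite{DLPS}, call a metric space \emph{Cantor connected} when for every $\eta>0$, any two points are joined by a finite chain whose steps have length less than $\eta$. Every connected metric space is Cantor connected.

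\begin{thm}\label{thm:main}
Let $X$ be a Cantor connected subset of $\ell_2$ with more than one point. Then $X$ is not oscillation stable.
\end{thm}

No homogeneity, convexity or rectifiability is assumed, and all isometric copies are allowed. In particular $X$ need not contain any normalized sum of its own points, so that the averaging arguments of distortion theory are unavailable.

Since $X$ is arbitrary, Theorem \ref{thm:main} applies to many spaces that are not themselves Euclidean.

\begin{thm}\label{thm:negative}
Let $X$ be a separable Cantor connected metric space with more than one point. Assume that there is an injective uniformly continuous map $u$ from $X$ to a Hilbert space such that $\|u(x)-u(y)\|$ depends only on $d(x,y)$. Then $X$ is not oscillation stable. This applies whenever $X$ has negative type, and whenever $X$ is a subset of an $L_p$ space with $1\leq p\leq 2$.
\end{thm}

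Kechris, Pestov and Todorcevic \cite{KPT} extended oscillation stability to topological groups. A bounded left uniformly continuous function on $G$ is oscillation stable in their sense when its extension to the left completion of $G$ has arbitrarily small oscillation on suitable right ideals. Hjorth \cite{Hj} proved that every non-trivial Polish group carries a function that is not oscillation stable. As $\mathbf{S}$ shows, such a function cannot always be found on a prescribed orbit. For unitary representations of connected groups, it can:

\begin{thm}\label{thm:unitary}
Let $G$ be a separable topological group with no proper open subgroup, let $\pi$ be a continuous unitary representation of $G$, and let $\xi$ be a vector that is not fixed by $G$. Then there is a bounded uniformly continuous function $f$ on the orbit of $\xi$ such that $g\mapsto f(\pi(g)\xi)$ is not oscillation stable.
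\end{thm}

Finally, $\Sp$ and $\mathbf{S}$ are both connected and ultrahomogeneous, and both have extremely amenable isometry groups (see \cite{NS}). Among such spaces, distortion is forced by the uniform structure:

\begin{thm}\label{thm:homogeneous}
Let $X$ be a complete separable ultrahomogeneous metric space with more than one point. Assume that $X$ is Cantor connected and that its isometry group is amenable. If $X$ embeds uniformly into $\ell_2$, then $X$ is not oscillation stable.
\end{thm}

The proof of Theorem \ref{thm:main} has a combinatorial part and a geometric part. The first attaches a decreasing random walk to every finite measure on $\N$. It requires that points of $X$ be represented by measures. On $\Sp$, this is done by squaring the coordinates, as in \cite{OS}, and one obtains a short proof of the Odell--Schlumprecht theorem in which no other norm appears. For an arbitrary $X$, the coordinates need not reflect the structure of the copies. The geometric part constructs a non-linear substitute for them.

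Section \ref{s:history} reviews related work. Section \ref{s:notation} introduces the tools, states the main technical result (Lemma \ref{l:remainders}) and derives Theorem \ref{thm:main} from it. Lemma \ref{l:remainders} is proved in section \ref{s:proof}. Section \ref{s:appendix} contains the proofs of Theorems \ref{thm:negative}--\ref{thm:homogeneous} and the short argument for $\Sp$.

\section{Indivisibility and connectedness.}\label{s:history}

For exact partitions, connectedness has long been known to be an obstruction. Delhomm\'e, Laflamme, Pouzet and Sauer \cite{DLPS} proved that an indivisible metric space has no Cantor connected subset with more than one point. The theorems of \cite{Go} and \cite{NS} show that this obstruction disappears in general once an error $\eps$ is tolerated. Sauer \cite{Sa1}, \cite{Sa2} extended the result of \cite{NS} to Urysohn spaces with other distance sets, and raised in \cite{Sa1} the general question of which metric spaces are oscillation stable. More recently, Bice, de Rancourt, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BRHK1}, \cite{BRHK2} treated $\mathbf{S}$ and $\ell_\infty$ by means of the Carlson--Simpson theorem, and introduced compact big Ramsey degrees.

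Theorem \ref{thm:main} says that inside $\ell_2$, connectedness remains an obstruction for approximate partitions. Its hypothesis cannot be weakened to the existence of large connected subsets. Indeed, let $X$ be the union of the unit spheres of mutually orthogonal subspaces of dimensions $1,2,3,\ldots$ Given $f$, Milman's theorem provides subspheres of unbounded dimensions, lying in distinct pieces of $X$, on each of which $f$ is almost constant. Along a subsequence the constants are almost equal. Hence $X$ is oscillation stable.

Two ideas in our proof have precedents. The recursion defining the walk was suggested by Moore's refutation of the non-associative Hindman theorem \cite{Mo}. The decomposition of a vector into a bounded combination of prescribed vectors and a part almost orthogonal to them, with a pigeonhole choice of scale, is familiar from arithmetic regularity; see \cite{Go2}.

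\section{Notations and definitions.}\label{s:notation}

We write $\N=\{1,2,\ldots\}$. The letter $\eta$ always denotes the inverse of an element of $\N$, the letters $\lambda,\Lambda$ denote elements of $\N$, and $L$ is a non-negative integer. Hilbert spaces are real.

In this section and the next, we assume towards a contradiction that $X$ is an oscillation stable, Cantor connected subset of a separable Hilbert space $H$, with more than one point. These properties pass to the closure, so we take $X$ closed. An \emph{embedding} is an isometric map from $X$ into $X$.

\subsection{A notion of largeness.}

\begin{defn}
Let $C$ be a copy and $\Gamma\subset X$. The set $\Gamma$ is \emph{unavoidable in $C$} when it meets every copy included in $C$. It is \emph{large in $C$} when for every copy $C'\subset C$, the set $C'\cap\Gamma$ includes a copy. When $C=X$, we omit the words ``in $C$''.
\end{defn}

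\begin{lemma}\label{l:large}
Let $C$ be a copy.
\begin{enumerate}[(i)]
\item Finite intersections of sets large in $C$ are large in $C$. The intersection of a set large in $C$ with a set unavoidable in $C$ is unavoidable in $C$.
\item If $T$ is an embedding and $\Gamma$ is large in $TX$, then $T^{-1}\Gamma$ is large.
\item If $\Gamma$ is unavoidable in $C$ and $\eps>0$, then $(\Gamma)_\eps$ is large in $C$.
\item If a finite union is unavoidable in $C$, then one of its terms is unavoidable in some copy included in $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (i), (ii) and (iv) follow from the definitions by passing to successive copies. For (iii), note that every copy is oscillation stable. Thus every copy in $C$ includes a copy on which $\min(1,\dist(\cdot,\Gamma))$ has oscillation less than $\min(1,\eps)$, and this function vanishes somewhere on that copy.
\end{proof}

For $a\in X$, let $B(a,\eta,L)$ be the set of points that can be reached from $a$ by a chain in $X$ of at most $L$ steps, each of length less than $\eta$. This set is $\{a\}$ if $L=0$, and is open in $X$ otherwise. We will often use the inclusions
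\[ T B(a,\eta,L)\subset B(Ta,\eta,L), \qquad B(a,\eta,L)\subset B(a',\eta,L+1), \]
valid for every embedding $T$ and every $a'\in X$ with $\|a-a'\|<\eta$.

\begin{lemma}\label{l:normal}
For all $a$ and $\eta$, some $B(a,\eta,L)$ includes a copy. Moreover, after translating and rescaling $X$ and replacing $H$ by a closed subspace, we may assume that:
\begin{enumerate}[(i)]
\item Every embedding extends to a linear isometry of $H$ into $H$.
\item $X$ is included in the unit sphere of $H$.
\item For $a\in X$ and $\eps>0$, the set $\{y\in X: |\ip{a}{y}|\leq\eps\}$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho(x)$ be the least $L$ with $x\in B(a,\eta,L)$. The values of $\rho$ at two points at distance less than $\eta$ differ by at most $1$. Partition $X$ according to $\rho$ modulo $4$, and take a copy within $\eta/2$ of one part. On this copy $\rho$ omits a residue class. As the copy is Cantor connected, the values of $\rho$ on it form an interval of integers, which must be finite. This proves the first statement, and shows that $X$ is bounded.

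Replace $H$ by the closed affine hull of $X$. A bounded subset of a Hilbert space lies in a unique closed ball of minimal radius, and we normalize so that for $X$ this is the unit ball. An embedding $T$ extends to an affine isometry of $H$ into $H$. The minimal ball of $TX$ has its center in $TH$, so it has center $T0$ and radius $1$. Since $TX$ also lies in the unit ball, $T0=0$. This gives (i).

The norm takes the same values on every copy and is almost constant on suitable copies. It is therefore constant on $X$, which gives (ii).

For (iii), inside a given copy take a copy on which $\ip{a}{\cdot}$ has oscillation less than $\eps/2$. If $|\ip{a}{y}|>\eps$ at one of its points, then for a fixed choice of sign, $\|y\pm\eps a/2\|^2\leq 1-\eps^2/4$ at all of its points. This is impossible, because the minimal ball of a copy has radius $1$.
\end{proof}

We keep these normalizations from now on.

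\subsection{Distances to large sets.}

For a non-empty $G\subset X$, let $[G]_\lambda$ be the closure of the set of finite sums $\sum c_ky_k$ with $y_k\in G$ and $\sum|c_k|\leq\lambda$. It is a closed convex symmetric set. For $x\in X$, put
\[ d_\lambda(x,G)=\dist(x,[G]_\lambda)\in[0,1], \]
and define
\[ \sigma(\eta,L)=\inf_{a\in X,\ \lambda\in\N}\ \ \sup_{G\ \mathrm{large}}\ \ \inf_{x\in B(a,\eta,L)} d_\lambda(x,G). \]
Thus $\sigma(\eta,L)$ measures how close one can come, in $L$ steps from a fixed point, to a bounded combination of points of an arbitrary large set.

\begin{lemma}\label{l:sigma}
For every $\eta$ there are $L(\eta),\lambda(\eta)\in\N$ such that:
\begin{enumerate}[(i)]
\item $\sigma(\eta,0)=1$, $\sigma(\eta,L(\eta))=0$, and $0\leq\sigma(\eta,L)-\sigma(\eta,L+1)\leq\eta$ for all $L$.
\item For every $L\leq L(\eta)$ and every copy $C$, there is $a\in X$ with the following property: whenever $G$ is large in $C$, some $x\in C\cap B(a,\eta,L)$ satisfies
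\[ d_{\lambda(\eta)}(x,G)<\sigma(\eta,L)+\eta. \]
\end{enumerate}
\end{lemma}

\begin{proof}
For the large set $G$ of Lemma \ref{l:normal}(iii), we have $d_\lambda(a,G)\geq 1-\lambda\eps$. Hence $\sigma(\eta,0)=1$. If $B(a,\eta,L)$ includes a copy, it meets every large set, and so $\sigma(\eta,L)=0$. The last assertion of (i) holds because $d_\lambda(\cdot,G)$ is $1$-Lipschitz.

For (ii), choose for each $L\leq L(\eta)$ a pair $(a_L,\lambda_L)$ for which the supremum in the definition is less than $\sigma(\eta,L)+\eta$, and let $\lambda(\eta)$ be the largest $\lambda_L$. If $C=TX$, take $a=Ta_L$. Given $G$, apply the choice of $a_L$ to the large set $T^{-1}G$, and then apply the linear isometry $T$.
\end{proof}

It is essential that $\lambda(\eta)$ does not depend on the copy.

\subsection{Remainders and measures.}

Put $\eps_l=100^{-l}$, and let $Z_l$ be the set of finite sums $\sum c_kx_k$ with $x_k\in X$ and $\sum|c_k|\leq l$. In the next lemma, $r_lz$ plays the role of the vector obtained from $z$ by erasing the coordinates before the $l$-th. The maps $r_l$ are not required to be linear or continuous.

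\begin{lemma}\label{l:remainders}
There are a Hilbert space $H_\infty\supset H$ and maps $r_l:Z_l\longrightarrow H_\infty$, $l\in\N$, with $\|r_lz\|\leq l$, such that:
\begin{enumerate}[(i)]
\item If $z\in Z_l$, $k\in\{l+1,l+2\}$ and $z'\in Z_k$, then
\[ |\ip{z-r_lz}{r_lz}|\leq\eps_l \quad\text{and}\quad |\ip{z-r_lz}{r_kz'}|\leq\eps_l. \]
\item The set $E_l=\{y\in X:\|y-r_ly\|\leq\eps_l\}$ is large.
\item Given $a$, $\eta$ and $L$, the following holds for all sufficiently large $l$. If $x\in B(a,\eta,L)$ and $w=\sum c_k\,r_lz_k$ is a finite sum with $z_k\in Z_l$ and $\sum|c_k|\leq l$, then
\[ \|x-w\|\geq\sigma(\eta,L)-3\eta. \]
\end{enumerate}
\end{lemma}

The proof is postponed to section \ref{s:proof}. Here we record some consequences. Throughout, the constants implied by $O(\cdot)$ are absolute. For $z\in Z_l$, put
\[ q_l(z)=\|r_lz\|^2, \qquad \Delta_lz=r_lz-r_{l+1}z=(z-r_{l+1}z)-(z-r_lz). \]
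By (i), $|\ip{z}{r_lz}-q_l(z)|\leq\eps_l$ and $|\ip{\Delta_lz}{r_{l+1}z}|\leq2\eps_l$. Therefore
\begin{gather}
\big|\,\|z-r_lz\|^2-\|z\|^2+q_l(z)\,\big|\leq 2\eps_l, \label{e:pyth}\\
\big|\,\|\Delta_lz\|^2-q_l(z)+q_{l+1}(z)\,\big|\leq 4\eps_l, \qquad \ip{\Delta_lz}{z}=\|\Delta_lz\|^2+O(\eps_l). \label{e:tele}
\end{gather}
If $z,z'\in Z_{l-1}$, the two expressions for $\Delta_lz$ show respectively that its inner products with $z'-r_{l-1}z'$ and with $r_{l+2}z'$ are $O(\eps_l)$. Hence
\begin{equation}\label{e:tri}
\ip{\Delta_lz}{z'}=\ip{\Delta_lz}{\Delta_{l-1}z'+\Delta_lz'+\Delta_{l+1}z'}+O(\eps_l).
\end{equation}

To each $x\in X$ we attach two measures on $\N$:
\[ \mu_x(l)=\max(0,\|\Delta_lx\|-2\eps_l)^2, \qquad \widetilde\mu_x(l)=\mu_x(l-1)+\mu_x(l)+\mu_x(l+1), \]
where $\mu_x(0)=0$. By \eqref{e:tele}, $\sum_l\|\Delta_lx\|^2\leq2$. So these measures have mass at most $2$ and $6$ respectively, and $\mu_x(l)=\|\Delta_lx\|^2+O(\eps_l)$. Property (iii) with $a=x$, $L=0$ and arbitrary $\eta$, together with \eqref{e:pyth}, shows that $q_l(x)\to0$. Thus
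\begin{equation}\label{e:tail}
\mu_x[N,\infty)=q_N(x)+O(\eps_N).
\end{equation}
If $y$ belongs to the large set $E_1\cap\dots\cap E_N$, then $\mu_y$ vanishes on $[1,N)$ and has mass $1+O(\eps_N)$. Finally, \eqref{e:tri} gives, for $x,y\in X$ and $l\geq2$,
\begin{equation}\label{e:overlap}
|\ip{\Delta_lx}{y}|\leq\sqrt{3\mu_x(l)\widetilde\mu_y(l)}+O(\eps_l).
\end{equation}

\subsection{Walks.}

For $0<s\leq6$, put $h(s)=\log\log(100/s)$. This function is decreasing, exceeds $1$, and tends to infinity at $0$. Let $(\theta_n)_{n\in\N}$ be independent random variables, uniformly distributed in $[0,1)$.

\begin{defn}
Let $\nu$ be a measure on $\N$ of mass at most $6$, and let $\nu(i)>0$. Write $F(n)=\nu[n,i]$ for $0\leq n\leq i$. The \emph{$\nu$-walk from $i$} starts at $i$, moves from $n\geq1$ to
\[ \min\big(n-1,\ \lfloor h(F(n))+\theta_n\rfloor\big), \]
and stops at $0$. Its law is denoted $\mathbb{P}^\nu_i$. For $m,N\in\N$, let $A(m,N)$ be the event that the walk visits some $n\geq N$ with $F(n)\geq1/m$, and put
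\[ p(\nu,m,N)=\sum_i\nu(i)\big(1-\mathbb{P}^\nu_i(A(m,N))\big). \]
\end{defn}

In words, the next position of the walk is read from the mass that it has already passed. As soon as that mass is substantial, the walk falls to a small integer. The first lemma says that in a suitable copy, this fall can be made to start arbitrarily far out.

\begin{lemma}\label{l:far}
Let $(\nu_x)_{x\in X}$ be measures on $\N$ of mass at most $6$, such that $\{x:\nu_x[1,N]=0\}$ is large for every $N$. Let $C$ be a copy and $\eps>0$. Then there are $m\geq3$ and a copy $C'\subset C$ such that for every $N$, the set
\[ \{x\in X: p(\nu_x,m,N)<\eps\} \]
is unavoidable in $C'$.
\end{lemma}

\begin{proof}
Suppose not, and fix an integer $J>12/\eps$. We can then choose successively integers $m_j,N_j$ and copies $C\supset C_1\supset\dots\supset C_J$ such that $p(\nu_x,m_j,N_j)\geq\eps$ for all $x\in C_j$, and
\[ m_1\geq\max(3,2/\eps), \qquad m_{j+1}>m_j, \qquad h(1/m_{j+1})\geq N_j. \]
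Let $N=\max N_j$, and take $x\in C_J$ such that $\nu=\nu_x$ vanishes on $[1,N]$. The integers $i$ with $\nu[1,i]<1/m_1$ have total mass at most $\eps/2$. Consider the walk from any other $i$ with $\nu(i)>0$. We claim that at most one of the events $A(m_j,N_j)$ fails.

Assume that $A(m_j,N_j)$ fails. Since $F(0)\geq1/m_j$, there is a first visited position $n'$ with $F(n')\geq1/m_j$, and $n'<N_j$. As $i>N$, this position has a predecessor $n$. We have $F(n)<F(0)$, so $n>N+1$. Thus $n'\neq n-1$, and $n'=\lfloor h(F(n))+\theta_n\rfloor$. It follows that $h(F(n))<N_j$. For every $k>j$ we then have $F(n)>1/m_k$, and $n$ witnesses $A(m_k,N_k)$. This proves the claim.

Consequently $J\eps\leq\sum_jp(\nu,m_j,N_j)\leq 6+J\eps/2$, contradicting the choice of $J$.
\end{proof}

The second lemma says that where two measures overlap, their walks can be made to coincide until they become small.

\begin{lemma}\label{l:couple}
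Let $R\geq1$ and $m,M,N\in\N$ satisfy $h(1/(Rm))+1<M<N$ and $e^{N-1}\geq2\log R$. Let $\nu,\nu'$ be measures on $\N$ of mass at most $6$. Let $\alpha(i)$ be the probability that the $\nu$-walk from $i$ visits $[M,N)$, with $\alpha(i)=0$ if $\nu(i)=0$. Then
\[ \sum_i\alpha(i)\sqrt{\nu(i)\nu'(i)}\leq\frac{12}{\sqrt R}+\sqrt{6p(\nu',m,N)}+108e^{-N}\log R. \]
\end{lemma}

\begin{proof}
Let $U$ be the set of $i$ such that $\nu[n,i]>R\nu'[n,i]$ for some $n\leq i$. Every finite subset of $U$ is covered by pairwise disjoint intervals of this kind: at each step, take an interval associated with the largest point not yet covered. Hence $\nu'(U)\leq6/R$, and by the Cauchy--Schwarz inequality $U$ contributes at most $6/\sqrt R$ to the sum. The same holds for the set $U'$ obtained by exchanging $\nu$ and $\nu'$.

Now let $i\notin U\cup U'$ with $\nu(i)\nu'(i)>0$, and run both walks from $i$ with the same variables $\theta_n$. Put $u(n)=h(\nu'[n,i])$ and $v(n)=h(\nu[n,i])$, so that $|e^{u(n)}-e^{v(n)}|\leq\log R$. Say that the walks \emph{separate early} when, from a common position $n$, the $\nu'$-walk moves to a position at least $N$ and the $\nu$-walk moves elsewhere. This requires $n>N$, $u(n)>N-1$, and
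\[ \lfloor u(n)+\theta_n\rfloor\neq\lfloor v(n)+\theta_n\rfloor. \]
When $u(n)>N-1$, we have $e^{v(n)}\geq e^{u(n)}/2$, so the last event has probability at most $|u(n)-v(n)|\leq2e^{-u(n)}\log R$. It is independent of the event that the $\nu'$-walk visits $n$, which depends only on the $\theta_k$ with $k>n$. The probability of early separation is therefore at most $2\log R$ times the expectation of
\[ \sum\{e^{-u(n)} : \text{the $\nu'$-walk visits $n$},\ n>N,\ u(n)>N-1\}. \]
If $n'$ is the position following such an $n$, then $e^{-u(n)}\leq e^{1-\max(n',N)}$. These positions $n'$ are distinct, and at most one is less than $N$. So the sum is at most $9e^{-N}$, and early separation has probability at most $18e^{-N}\log R$.

Suppose that the walks do not separate early and that $A(m,N)$ holds for the $\nu'$-walk. Then the $\nu$-walk visits some $n\geq N$ with $\nu[n,i]\geq1/(Rm)$. Its next position is less than $M$, so it never visits $[M,N)$. Hence
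\[ \alpha(i)\leq1-\mathbb{P}^{\nu'}_i(A(m,N))+18e^{-N}\log R. \]
Multiply by $\sqrt{\nu(i)\nu'(i)}$, sum over $i$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} from Lemma \ref{l:remainders}.}\label{ss:main}

We look for a point whose walks must visit an interval $[M,N)$ by Lemma \ref{l:far}, but must avoid it by Lemma \ref{l:couple}. The parameters are chosen in the following order.

\begin{enumerate}[(a)]
\item Apply Lemma \ref{l:far} to $(\mu_x)$, the copy $X$ and the error $1/4$. This gives $m\geq3$ and a copy $C_1$. Put $\delta=1/(4m)$.
\item Choose $\eta$ sufficiently small in terms of $\delta$ alone, and put $\lambda=\lambda(\eta)$.
\item Choose $R\geq1$ and $\eps>0$ such that $\lambda(12/\sqrt R+\sqrt{6\eps})\leq\eta$.
\item Apply Lemma \ref{l:far} to $(\widetilde\mu_x)$, the copy $C_1$ and the error $\eps$. This gives $m'$ and a copy $C_2\subset C_1$.
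\item Choose an integer $M>h(1/(Rm'))+1$.
\end{enumerate}

For $x\in X$ and $0\leq j\leq4m-2$, put
\[ I_j(x)=\{i\in\N : \mu_x(i)>0,\ \ j\delta\leq\mu_x[i+1,\infty)<(j+1)\delta\}, \]
and let $\Gamma_j$ be the set of $x\in X$ such that
\[ \sum_{i\in I_j(x)}\mu_x(i)\,\mathbb{P}^{\mu_x}_i(A(m,M))\geq\delta/2. \]

\begin{claimm}
There are $j$ and a copy $C_3\subset C_2$ such that $C_3\subset(\Gamma_j)_{\eta/2}$.
\end{claimm}

\begin{proof}
The set of $x$ with $|\mu_x(\N)-1|<\delta$ and $p(\mu_x,m,M)<1/4$ is unavoidable in $C_2$. For such an $x$, the integers $i$ with $\mu_x[i+1,\infty)\geq1-\delta$ have total mass at most $2\delta$. The sums defining the sets $\Gamma_j$ therefore add up to at least $1-3\delta-1/4\geq1/2$, and $x$ lies in some $\Gamma_j$. Apply items (iv) and (iii) of Lemma \ref{l:large}.
\end{proof}

Fix such $j$ and $C_3$, and put $s=(j+2)\delta\leq1$. By Lemma \ref{l:sigma}(i), there is $L\leq L(\eta)$ such that $\sigma=\sigma(\eta,L)$ satisfies $|1-\sigma^2-s|\leq2\eta$. Let $a$ be given by Lemma \ref{l:sigma}(ii) for $L$ and $C_3$. Last, choose $N>\max(M,\lambda+2)$ so large that
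\[ \lambda\eps_{N-1}\leq\eta, \qquad 108\lambda e^{-N}\log R\leq\eta, \]
and that Lemma \ref{l:remainders}(iii) holds for $B(a,\eta,L+1)$ and all $l\geq N-1$. In particular $e^{N-1}\geq2\log R$.

The set
\[ Y=\{y\in E_{N-1}\cap E_{N+1} : p(\widetilde\mu_y,m',N)<\eps\} \]
is unavoidable in $C_3$, so $(Y)_{\eta/\lambda}$ is large in $C_3$. By the choice of $a$, some point of $C_3\cap B(a,\eta,L)$ is at distance less than $\sigma+\eta$ from $[(Y)_{\eta/\lambda}]_\lambda$. Moving that point into $\Gamma_j$, and moving the points of the approximating sum into $Y$, we obtain $x\in\Gamma_j\cap B(a,\eta,L+1)$ and a decomposition
\begin{equation}\label{e:dec}
x=z+\sum_kc_ky_k, \qquad y_k\in Y, \quad \sum_k|c_k|\leq\lambda, \quad \|z\|\leq\sigma+3\eta.
\end{equation}
The sum is finite, and $z\in Z_{\lambda+1}\subset Z_{N-1}$.

\begin{claimm}\label{c:cut}
We have $q_{N-1}(z)=O(\eta)$ and $\mu_x[N,\infty)=s+O(\eta)$.
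\end{claimm}

\begin{proof}
Since $\sigma(\eta,L+1)\geq\sigma-\eta$ and $y_k\in E_{N-1}$, Lemma \ref{l:remainders}(iii) gives
\[ \|z-r_{N-1}z\|\geq\Big\|x-\sum_kc_kr_{N-1}y_k-r_{N-1}z\Big\|-\lambda\eps_{N-1}\geq\sigma-5\eta. \]
The first assertion now follows from \eqref{e:pyth} and $\|z\|\leq\sigma+3\eta$.

Put $u=x-r_Nx$. Lemma \ref{l:remainders}(iii) gives $\|u\|\geq\sigma-4\eta$, and \eqref{e:pyth} gives $\|u\|\leq2$. As $y_k\in E_{N+1}$, Lemma \ref{l:remainders}(i) gives $\ip{u}{y_k}=O(\eps_N)$. Hence
\[ \|u\|^2=\ip{u}{x}+O(\eps_N)=\ip{u}{z}+O(\eta)\leq\tfrac12\|u\|^2+\tfrac12\|z\|^2+O(\eta). \]
So $\|u\|^2=\sigma^2+O(\eta)$. The second assertion follows from \eqref{e:pyth} and \eqref{e:tail}.
\end{proof}

Let $\alpha(i)$ be the probability that the $\mu_x$-walk from $i$ visits $[M,N)$, and put
\[ S=\sum_{i\geq N}\alpha(i)\mu_x(i). \]

We first bound $S$ from below. As $\eta$ is small, Claim \ref{c:cut} gives
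\[ (j+1)\delta<\mu_x[N,\infty)<(j+3)\delta. \]
Thus every $i\in I_j(x)$ satisfies $i\geq N$ and $\mu_x[N,i]<3\delta<1/m$. For the walk from such an $i$, a position witnessing $A(m,M)$ must lie in $[M,N)$. Since $x\in\Gamma_j$, we get $S\geq\delta/2$.

We now bound $S$ from above. By \eqref{e:tele} and \eqref{e:dec},
\[ \mu_x(i)=\ip{\Delta_ix}{z}+\sum_kc_k\ip{\Delta_ix}{y_k}+O(\eps_i). \]
By \eqref{e:tele} and Claim \ref{c:cut}, $\sum_{i\geq N-1}\|\Delta_iz\|^2=O(\eta)$. So \eqref{e:tri} and the Cauchy--Schwarz inequality give $\sum_{i\geq N}|\ip{\Delta_ix}{z}|=O(\sqrt\eta)$. Using \eqref{e:overlap}, and then Lemma \ref{l:couple} with $\nu=\mu_x$, $\nu'=\widetilde\mu_{y_k}$ and $m'$ in place of $m$, we obtain
\[ S\leq\sqrt3\sum_k|c_k|\sum_i\alpha(i)\sqrt{\mu_x(i)\widetilde\mu_{y_k}(i)}+O(\sqrt\eta)\leq2\sqrt3\,\eta+O(\sqrt\eta). \]
Hence $\delta/2\leq S=O(\sqrt\eta)$. The implied constant is absolute, so this is a contradiction when $\eta$ is chosen small enough in (b). \qed

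\section{Proof of Lemma \ref{l:remainders}.}\label{s:proof}

For $x\in X$, the vector $r_lx$ will be the nearest point to $x$ in a set of the form $[G]_\lambda$. Almost orthogonality will hold provided that this point hardly moves when $\lambda$ is increased and $G$ is replaced by the sets used at the next two levels. Oscillation stability gives such a property on a copy of $X$, or equivalently on $X$ itself once it is placed inside a larger copy (subsections \ref{ss:remote} and \ref{ss:regular}). In subsection \ref{ss:tower} we obtain an infinite tower of compatible extensions, and in subsection \ref{ss:construction} we define the maps.

Fix a dense subset $\{a_i:i\in\N\}$ of $X$.

\subsection{Remote sequences.}\label{ss:remote}

\begin{defn}
A decreasing sequence $\G=(G_n)_{n\in\N}$ of non-empty closed subsets of $X$ is \emph{remote} when for all $i,\eta,L,\lambda$,
\[ \lim_{n\to\infty}\ \inf_{x\in B(a_i,\eta,L)}d_\lambda(x,G_n)\geq\sigma(\eta,L). \]
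It is \emph{large} when every $G_n$ is large.
\end{defn}

\begin{lemma}\label{l:remote}
There is a large remote sequence. Moreover, if $\G$ is remote, then for all $a\in X$ and all $\eta,L,\lambda$, every sufficiently large $n$ satisfies
\[ \forall x\in B(a,\eta,L)\quad d_\lambda(x,G_n)\geq\sigma(\eta,L)-2\eta. \]
\end{lemma}

\begin{proof}
For each of the countably many tuples $(i,\eta,L,\lambda,k)$, the definition of $\sigma$ provides a large set $G$ such that $d_\lambda(x,G)\geq\sigma(\eta,L)-1/k$ on $B(a_i,\eta,L)$. We may replace $G$ by its closure. Enumerate these sets and let $G_n$ be the intersection of the first $n$. This gives a large remote sequence. For the second statement, include $B(a,\eta,L)$ in some $B(a_i,\eta,L+1)$ and use Lemma \ref{l:sigma}(i).
\end{proof}

\subsection{Regular embeddings.}\label{ss:regular}

By remoteness, a point that is reached by a short chain from $a_i$ is far from $[G_n]_\lambda$. On a suitable copy, a converse holds.

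\begin{defn}
Let $\G$ be remote. An embedding $V$ is \emph{$\eta$-regular for $\G$} when for all $x\in X$, $n\in\N$ and $L\leq L(\eta)$,
\[ d_{\lambda(\eta)}(Vx,G_n)\leq\sigma(\eta,L)+2\eta \quad\text{or}\quad Vx\in\bigcup_{i\leq n}\overline{B(a_i,\eta,L+2)}. \]
\end{defn}

\begin{lemma}\label{l:regular}
If $\G$ is a large remote sequence, then for every $\eta$ there is an embedding that is $\eta$-regular for $\G$.
\end{lemma}

\begin{proof}
For $L\leq L(\eta)$, let $\Omega_L$ be the set of $x\in X$ such that for every $n$,
\[ d_{\lambda(\eta)}(x,G_n)\leq\sigma(\eta,L)+\eta \quad\text{or}\quad x\in\bigcup_{i\leq n}B(a_i,\eta,L+1). \]
This set is unavoidable. Indeed, let $C$ be a copy, let $a$ be given by Lemma \ref{l:sigma}(ii), and choose $i$ with $\|a-a_i\|<\eta$. As $G_i$ is large, there is $x\in C\cap B(a_i,\eta,L+1)$ with $d_{\lambda(\eta)}(x,G_i)<\sigma(\eta,L)+\eta$. This point satisfies the first alternative for $n\leq i$, and the second for $n\geq i$.

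By Lemma \ref{l:large}, the intersection of the finitely many sets $(\Omega_L)_{\eta/2}$ includes a copy $VX$. The embedding $V$ is as required.
\end{proof}

Chains are preserved by all embeddings. This is why regularity for one remote sequence gives information about every other.

\begin{lemma}\label{l:compare}
Let $V$ be $\eta$-regular for $\G$, let $W$ be an embedding, and let $\G'$ be remote. Given $n$ and $\Lambda$, every sufficiently large $k$ satisfies
\[ \forall x\in X\quad d_\Lambda(WVx,G'_k)\geq d_{\lambda(\eta)}(Vx,G_n)-8\eta. \]
\end{lemma}

\begin{proof}
Take $k$ so large that the conclusion of Lemma \ref{l:remote} holds for $G'_k$, for $\Lambda$, and for the finitely many sets $B(Wa_i,\eta,L+3)$ with $i\leq n$ and $L\leq L(\eta)$. Let $x\in X$ and $D=d_{\lambda(\eta)}(Vx,G_n)$. We may assume that $D>2\eta$. Let $L$ be least with $\sigma(\eta,L)+2\eta<D$. Then $1\leq L\leq L(\eta)$, and minimality gives $\sigma(\eta,L)\geq D-3\eta$. By regularity, $Vx\in B(a_i,\eta,L+3)$ for some $i\leq n$. So $WVx\in B(Wa_i,\eta,L+3)$, and
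\[ d_\Lambda(WVx,G'_k)\geq\sigma(\eta,L+3)-2\eta\geq\sigma(\eta,L)-5\eta\geq D-8\eta. \qedhere \]
\end{proof}

\subsection{An infinite tower.}\label{ss:tower}

For remote sequences $\G$ and $\G'$, write $\G'\prec\G$ when for every $\eta$ there is an embedding $V$, $\eta$-regular for $\G'$, such that
\[ \forall n\ \exists k\quad VG_k\subset G'_n. \]

We need an infinite descending chain for $\prec$. Lemma \ref{l:regular} only allows us to construct $\G$ from $\G'$, which is the wrong direction. We reverse it with the boundedness theorem for analytic relations \cite[Theorem 31.1]{Ke}: \emph{a well-founded analytic relation on a standard Borel space has countable rank.}

\begin{lemma}\label{l:tower}
There are remote sequences $\G^0,\G^1,\ldots$ such that $\G^{l}\prec\G^{l-1}$ for all $l\geq1$.
\end{lemma}

The sequences $\G^l$ are not claimed to be large.

\begin{proof}
We first check that $\prec$ is analytic. The embeddings form a Polish space under pointwise convergence. The non-empty closed subsets of $X$ form a standard Borel space under the Effros structure, and there are Borel maps $s_j$ from this space to $X$ such that $\{s_j(G):j\in\N\}$ is a dense subset of $G$ for every $G$; see \cite[Theorems 12.6 and 12.13]{Ke}. Using rational combinations of the points $s_j(G)$, we see that $d_\lambda(x,G)$ is Borel in $(x,G)$. The conditions $G\subset G'$ and $VG\subset G'$ are Borel as well, since they can be tested on the points $s_j(G)$.

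The infimum in the definition of remoteness may be restricted to the points $a_j$ lying in $B(a_i,\eta,L)$. Thus the remote sequences form a standard Borel space. The condition defining regularity is closed in $x$, so it too can be tested on the points $a_j$, and it is Borel in $(V,\G)$. The relation $\prec$ is therefore a countable intersection of analytic relations, and is analytic.

Suppose that $\prec$ is well-founded. Then its rank function takes only countably many values. Choose large remote sequences $\mathbf{K}^1,\mathbf{K}^2,\ldots$ that realize every value taken on a large remote sequence. By Lemma \ref{l:regular}, there are embeddings $V_{i,j}$ that are $(1/j)$-regular for $\mathbf{K}^i$. Put
\[ G_n=K^1_n\cap\bigcap_{i,j\leq n}V_{i,j}^{-1}K^i_n. \]
These sets are closed, large and decreasing. The sequence $\G$ is remote because $G_n\subset K^1_n$. Moreover $V_{i,j}G_k\subset K^i_n$ whenever $k\geq\max(i,j,n)$, so that $\mathbf{K}^i\prec\G$ for every $i$. The rank of the large remote sequence $\G$ thus exceeds that of every $\mathbf{K}^i$, a contradiction.
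\end{proof}

\subsection{Construction of the maps $r_l$.}\label{ss:construction}

Choose $\eta_l$ such that
\[ l(l+2)\sqrt{17\eta_l}\leq\eps_l/2, \]
and put $\lambda_l=\lambda(\eta_l)$. In particular $8\eta_l\leq\eps_l$. Take the sequences $\G^l$ of Lemma \ref{l:tower}, and let $V_l$ be an $\eta_l$-regular embedding witnessing $\G^l\prec\G^{l-1}$. Let $H_\infty$ be the completion of the direct limit of the linear isometries
\[ H\xrightarrow{\ V_1\ }H\xrightarrow{\ V_2\ }H\xrightarrow{\ V_3\ }\cdots \]
Inside $H_\infty$ we obtain sets $X=X_0\subset X_1\subset X_2\subset\cdots$, each identified with $X$, where the inclusion of $X_{l-1}$ in $X_l$ corresponds to $V_l$. We regard $G^l_n$ as a subset of $X_l$. Then, for $l\leq l'$,
\begin{equation}\label{e:nested}
\text{every $G^{l'}_k$ includes $G^l_n$ for all sufficiently large $n$.}
\end{equation}
From now on, $Z_l$ and $B(a,\eta,L)$ refer to $X=X_0$.

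We define $r_l$ by recursion on $l$, together with two integers $n(l)$ and $k(l)$. First choose $n(l)$ so large that:
\begin{enumerate}[(A)]
\item $G^l_{n(l)}\subset G^{l'+2}_{k(l')}$ for each $l'\in\{l-2,l-1\}$ with $l'\geq1$.
\item $d_{l^2\lambda_l}(x,G^l_{n(l)})\geq\sigma(\eta,L)-2\eta$ whenever $x\in B(a_i,\eta,L)$ and $i,1/\eta,L\leq l$.
\end{enumerate}
This is possible by \eqref{e:nested} and by Lemma \ref{l:remote} applied in $X_l$. Put
\[ J=1/\eta_l, \qquad R_l=(l+2)\max(\lambda_l,\lambda_{l+1},\lambda_{l+2}), \]
and fix an integer $\Lambda\geq2lR_l/\eps_l$.

Starting from $n_0=n(l)$, choose alternately integers $k_0<\dots<k_{J-1}$ and $n_0<\dots<n_J$ such that for $0\leq j<J$,
\begin{gather}
\forall x\in X\quad d_\Lambda(x,G^{l+2}_{k_j})\geq d_{\lambda_l}(x,G^l_{n_j})-8\eta_l, \label{e:ladder1}\\
G^l_{n_{j+1}}\subset G^{l+2}_{k_j}. \label{e:ladder2}
\end{gather}
Here $k_j$ comes from Lemma \ref{l:compare} with $V=V_l$ and $W=V_{l+2}V_{l+1}$, and $n_{j+1}$ comes from \eqref{e:nested}. Put $k(l)=k_{J-1}$.

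For $x\in X$, let $P_jx$ be the nearest point to $x$ in $[G^l_{n_j}]_{\lambda_l}$, and let $Q_jx$ be the nearest point to $x$ in $[G^{l+2}_{k_j}]_\Lambda$. The numbers $D_j(x)=\|x-P_jx\|$ lie in $[0,1]$ and are non-decreasing in $j$.

\begin{claimm}\label{c:average}
For every $x\in X$, $\ \frac1J\sum_{j<J}\|P_{j+1}x-Q_jx\|\leq\sqrt{17\eta_l}$.
\end{claimm}

\begin{proof}
The nearest point $Q_jx$ satisfies
\begin{equation}\label{e:nearest}
\forall w\in[G^{l+2}_{k_j}]_\Lambda\quad \ip{x-Q_jx}{w-Q_jx}\leq0.
\end{equation}
By \eqref{e:ladder2}, we may take $w=P_{j+1}x$. Together with \eqref{e:ladder1}, this gives
\[ \|P_{j+1}x-Q_jx\|^2\leq D_{j+1}(x)^2-\|x-Q_jx\|^2\leq D_{j+1}(x)^2-D_j(x)^2+16\eta_l. \]
The average of the right-hand side over $j<J$ is at most $17\eta_l$. Conclude by the Cauchy--Schwarz inequality.
\end{proof}

For each $z\in Z_l$, fix a representation $z=\sum_ic_ix_i$ with $x_i\in X$ and $\sum|c_i|\leq l$. When $z\in X$, use the representation $z=1\cdot z$. By Claim \ref{c:average}, there is $j=j(z)<J$ such that
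\begin{equation}\label{e:choice}
\sum_i|c_i|\,\|P_{j+1}x_i-Q_jx_i\|\leq l\sqrt{17\eta_l}.
\end{equation}
Define
\[ r_lz=\sum_ic_iP_{j+1}x_i\ \in\ [G^l_{n_{j+1}}]_{l\lambda_l}\subset[G^l_{n(l)}]_{l\lambda_l}. \]
Projection onto a closed convex set containing $0$ does not increase norms, so $\|r_lz\|\leq l$. This completes the recursion. It remains to verify the three properties.

\emph{Property (i).} Let $z\in Z_l$ and $j=j(z)$. Let $w$ be $r_lz$, or any value of $r_{l+1}$ or of $r_{l+2}$. Then $\|w\|\leq l+2$ and $w\in[G^{l+2}_{k_j}]_{R_l}$. The latter follows from \eqref{e:ladder2} in the first case, and from (A) at stages $l+1$ and $l+2$ in the other two. Applying \eqref{e:nearest} to $\pm(\Lambda/R_l)w$, we get, for every $x\in X$,
\[ |\ip{x-Q_jx}{w}|\leq\frac{R_l}{\Lambda}\ip{x-Q_jx}{Q_jx}\leq\frac{R_l}{\Lambda}. \]
Now
\[ z-r_lz=\sum_ic_i(x_i-Q_jx_i)+\sum_ic_i(Q_jx_i-P_{j+1}x_i). \]
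By \eqref{e:choice}, it follows that $|\ip{z-r_lz}{w}|\leq lR_l/\Lambda+l(l+2)\sqrt{17\eta_l}\leq\eps_l$.

\emph{Property (ii).} For $y\in X$ we have $\|y-r_ly\|\leq D_J(y)$. Let $\G'$ be a large remote sequence in $X_l$. Apply Lemma \ref{l:compare} with $V=V_l$, with $W$ the identity and with $n=n_J$. It provides $k$ such that $D_J(y)\leq d_1(y,G'_k)+8\eta_l$ for all $y\in X$. Hence $E_l$ includes $X\cap G'_k$, which is large in $X$ by Lemma \ref{l:large}(ii).

\emph{Property (iii).} Choose $i$ such that $B(a,\eta,L)\subset B(a_i,\eta,L+1)$, and let $l\geq\max(i,1/\eta,L+1)$. The vector $w$ of the statement lies in $[G^l_{n(l)}]_{l^2\lambda_l}$. So (B) gives $\|x-w\|\geq\sigma(\eta,L+1)-2\eta\geq\sigma(\eta,L)-3\eta$.

This proves Lemma \ref{l:remainders}, and with it Theorem \ref{thm:main}. \qed

\section{Appendix.}\label{s:appendix}

\subsection{Proofs of Theorems \ref{thm:negative}, \ref{thm:unitary} and \ref{thm:homogeneous}.}

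\begin{proof}[Proof of Theorem \ref{thm:negative}]
The set $u(X)$ is separable and Cantor connected, and has more than one point. The map $u$ sends copies of $X$ to copies of $u(X)$. If $f$ is bounded and uniformly continuous on $u(X)$, so is $f\circ u$ on $X$. Thus $u(X)$ would be oscillation stable if $X$ were, contrary to Theorem \ref{thm:main}. By Schoenberg's theorems \cite{Sch}, one can arrange $\|u(x)-u(y)\|=d(x,y)^{1/2}$ when $X$ has negative type, and $\|u(x)-u(y)\|=d(x,y)^{p/2}$ when $X\subset L_p$ with $1\leq p\leq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
Let $X$ be the closure of the orbit of $\xi$. It is separable and has more than one point. For every $\eta$, consider the set of $g$ such that $\pi(g)\xi$ is joined to $\xi$ by a chain in $X$ with steps shorter than $\eta$. This is an open subgroup, hence all of $G$. So $X$ is Cantor connected. By Theorem \ref{thm:main}, there are $\eps>0$ and a bounded uniformly continuous $f$ on $X$ with oscillation at least $\eps$ on every copy.

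Let $\tau$ belong to the left completion of $G$, and let $(g_i)$ be a left Cauchy net converging to $\tau$. The operators $\pi(g_i)$ converge strongly to an isometry $T$ with $TX\subset X$. The extension of $g\mapsto f(\pi(g)\xi)$ takes the value $f(T\pi(g)\xi)$ at $\tau g$. Its oscillation on $\tau G$ is therefore at least $\eps$, and every right ideal includes such a set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
We average a kernel, as in \cite{AMM}. Let $v$ be a uniform embedding of $X$ into $\ell_2$. The kernel $\kappa(x,y)=\exp(-\|v(x)-v(y)\|^2)$ is positive definite \cite{Sch}. For fixed $x,y$, the function $g\mapsto\kappa(gx,gy)$ on the isometry group is bounded and left uniformly continuous for the topology of pointwise convergence. Amenability provides a mean on such functions that is invariant under right translations. Applying it yields an invariant positive definite kernel $\bar\kappa$, and hence a map $u$ into a Hilbert space with $\|u(x)-u(y)\|^2=2-2\bar\kappa(x,y)$. As $v$ is a uniform embedding, $u$ is injective and uniformly continuous. By ultrahomogeneity, $\bar\kappa(x,y)$ depends only on $d(x,y)$. Theorem \ref{thm:negative} applies.
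\end{proof}

\subsection{The case of the sphere.}

For $X=\Sp$, the copies are the unit spheres of the closed infinite-dimensional subspaces, and Lemmas \ref{l:sigma} and \ref{l:remainders} can be bypassed. Put $\mu_x(i)=\widetilde\mu_x(i)=x_i^2$ and $\lambda=1$. Choose $m,\delta,\eta,R,\eps,m',M,j,C_3$ and $s$ as in subsection \ref{ss:main}. Fix $v\in C_3$, and take $N$ large, with $\mu_v[N,\infty)\leq\eta^2$. By Lemma \ref{l:far}, there is $y\in C_3$ that is orthogonal to $v$, is supported on $[N,\infty)$, and satisfies $p(\mu_y,m',N)<\eps$. The point
\[ \sqrt{1-s}\;v+\sqrt s\;y \]
lies in $C_3$, so it is within $\eta$ of some $x\in\Gamma_j$. The restriction of $x$ to $[N,\infty)$ is within $2\eta$ of $\sqrt s\,y$. Hence $\mu_x[N,\infty)=s+O(\eta)$, and as before Lemma \ref{l:couple} gives the contradiction
\[ \delta/2\leq\sum_{i\geq N}\alpha(i)x_i^2\leq\sum_{i\geq N}\alpha(i)|x_i||y_i|+2\eta=O(\eta). \]
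The Odell--Schlumprecht theorem for $\Sp$ thus follows from Lemmas \ref{l:large}, \ref{l:far} and \ref{l:couple} alone.

\subsection{Two remaining questions.}

Separability is used in section \ref{s:proof}, and we do not know whether Theorem \ref{thm:main} holds for non-separable subsets of Hilbert spaces. We also use that the embeddings of $X$ preserve the inner product. We do not know whether Theorem \ref{thm:homogeneous} remains true without ultrahomogeneity and amenability.

\end{document}
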